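\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\BB}{\mathbb B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sW}{\mathsf W}
\newcommand{\sP}{\mathsf P}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\CHM}{CHM}
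\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\age}{age}

\begin{document}

\title[Motivic crepant resolution correspondence]{The motivic crepant resolution correspondence in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a projective crepant resolution of a projective Gorenstein orbifold. We prove that the quantum corrected product on the Chow motive of $Y$ converges in a finite-dimensional space of correspondences. After analytic continuation, the resulting algebra objects become isomorphic to the orbifold motive deformed along its sectors of age one. We also prove that these algebras come from an irreducible algebraic family, which contains the undeformed orbifold motive. No assumption is made on the dimension, on the stabilizers or on the fibres of the resolution.
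\end{abstract}
\maketitle

\section{Introduction}

Let $G\subset \mathrm{SL}(V)$ be a finite group and $Y\to V/G$ a crepant resolution. The McKay correspondence, in the form proved by Batyrev \cite{Bat} and Denef--Loeser \cite{DL}, says that $b_{2i}(Y)$ is the number of conjugacy classes of $G$ of age $i$. Thus $H^*(Y)$ is isomorphic, as a graded vector space, to the orbifold cohomology $H^*_{orb}([V/G])$ of Chen and Ruan \cite{ChR}. Both spaces are rings, and for a proper orbifold both rings are realizations of algebra objects in the category of Chow motives. Fu and Tian \cite{FT} showed that for surfaces these two algebra objects are isomorphic.

In higher dimension, Ruan \cite{Ruan} proposed to correct the cup product by the rational curves that the resolution contracts. Throughout the paper, $\cX$ is a connected smooth proper Gorenstein orbifold with projective coarse space $X$, and $f\colon Y\to X$ is a projective crepant resolution. The exceptional prime divisors $E_1,\dots,E_r$ correspond to the components of age one, or \emph{junior sectors}, of the inertia stack \cite{IR}. Let $e_1,\dots,e_r$ be the fundamental classes of these sectors, and put
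\[
\fa_\sY=\bigoplus_i\C E_i,\qquad \fa_\sX=\bigoplus_i\C e_i .
\]
Gromov--Witten theory provides two formal families of products (\S\ref{ss:products}). The \emph{quantum corrected product} $\star_\tau$ on the motive $\h(Y)$ depends on $\tau\in\fa_\sY$. The product $\circ_t$ on the orbifold motive $\h_{orb}(\cX)$ depends on $t\in\fa_\sX$, and $\circ_0$ is the orbifold product.

\begin{conj}[Motivic crepant resolution conjecture]\label{conj}
Both families converge. Up to a change of parameters and isomorphisms of algebra objects, $(\h_{orb}(\cX),\circ_t)$ is an analytic continuation of $(\h(Y),\star_\tau)$.
\end{conj}

In cohomology, this is predicted by the conjectures of \cite{Ruan,BG,CIT,CR}, restricted to contracted curves. The motivic question is raised in \cite[\S2.4]{FT}, together with the obstacle to formulating it: one has to give a meaning to convergence in Chow groups. The motivic results of \cite{FT,FTV,FT2} accordingly concern cases with no quantum corrections.

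The cohomological results concern special geometries. They include ADE singularities \cite{Per,CCIT1,LP}, toric orbifolds and complete intersections in them \cite{CIJ}, and Hilbert--Chow morphisms \cite{LQ,PT,Nes}. Convergence is itself a difficulty, since the general bound available for Gromov--Witten invariants is factorial in the degree \cite{McL}; see also \cite{Ir2}.

Our main result proves Conjecture \ref{conj}, and shows in addition that the family is algebraic.

\begin{thm}[Motivic crepant resolution correspondence]\label{thm:main}
Let $\cX$ and $Y$ be as above, of any dimension.
\begin{enumerate}[(i)]
\item \emph{(Convergence.)} The coefficients of $\star_\tau$ and of $\circ_t$ span finite-dimensional spaces of Chow correspondences. The series $\star_\tau$ converges when $-\mathrm{Re}\,\tau$ is sufficiently $f$-ample, and $\circ_t$ converges on a ball $\BB\subset\fa_\sX$ centred at $0$.
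\item \emph{(Continuation.)} There are a holomorphic map $\tau\colon\BB\to\fa_\sY$ and a proper analytic subset $Z\subset \BB$ with the following property. The map $\tau$ is locally biholomorphic on $\BB\setminus Z$, the product $\star_\tau$ continues analytically to the points $\tau(t)$ for $t\notin Z$, and there are isomorphisms of algebra objects in $\CHM_\C$
\[
\phi_t\colon\bigl(\h(Y),\star_{\tau(t)}\bigr)\xrightarrow{\ \sim\ }\bigl(\h_{orb}(\cX),\circ_t\bigr),\qquad t\in\BB\setminus Z,
\]
which depend meromorphically on $t\in\BB$. In particular, there are isomorphisms of graded $\C$-algebras
\begin{align*}
(\CH^*(Y),\star_{\tau(t)})&\simeq(\CH^*_{orb}(\cX),\circ_t),\\
(H^*(Y),\star_{\tau(t)})&\simeq(H^*_{orb}(\cX),\circ_t).
\end{align*}
\item \emph{(Algebraicity.)} There is an irreducible affine variety $\mathcal M$ of algebra structures on $\h(Y)$, stable under a connected algebraic group $\cG_0$ of automorphisms of $\h(Y)$, which contains all the $\star_\tau$. Their $\cG_0$-orbits cover a non-empty analytic open subset of $\mathcal M$, and some point of $\mathcal M$ is isomorphic to the orbifold motive $(\h_{orb}(\cX),\circ_0)$.
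\end{enumerate}
\end{thm}

By (iii), any $r+1$ rational $\cG_0$-invariants of $\star_\tau$ are algebraically dependent. For toric orbifolds this kind of algebraicity is explained by the mirror family. No mirror is used here.

Part (ii) glues the two families into one connected holomorphic family of algebra objects, whose fibre at $t=0$ is the orbifold motive. Two expected refinements (cf.\ \cite{Ruan,CR}) are \emph{not} proved here. We do not show that the numbers $e^{\tau(0)\cdot\beta}$ are roots of unity, and in general we do not exclude a pole of $\phi_t^{\pm1}$ at $t=0$. For semismall resolutions there is no pole.

\begin{cor}\label{cor}
If $f$ is semismall, one can take $Z$ empty, $\phi_t$ constant and $\tau(t)$ affine. In particular, if $\cX$ and $Y$ are holomorphic symplectic, then $\h(Y)\simeq\h_{orb}(\cX)$ as algebra objects, as conjectured in \cite{FTV}.
\end{cor}

The proof has three parts. In \S\ref{s:models} we show that identities between the correspondences we need can be tested in the equivariant cohomology of linear quotients. In \S\ref{s:formal} we place $\cX$ and $Y$ at the two ends of a birational cobordism \cite{Wl}. Its general fibre over $X$ is $\PP^1$, and the two ends are exchanged by the Galois involution of the equivariant quantum cohomology of $\PP^1$. In \S\ref{s:analytic} we compare orders of vanishing at the two ends. This gives algebraicity, from which convergence and continuation follow.

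Comparing two fixed divisors through equivariant quantum cohomology is the strategy of Iritani's work on blow-ups \cite{Ir1}, and the localization step goes back to Givental and Brown \cite{Br}. The dimension count in \S\ref{ss:alg} is modelled on classical algebraicity criteria; see \cite{Bost}.

\medskip
\noindent\textbf{Convention:} We work over $\C$, and Chow groups, motives and cohomology have complex coefficients. An \emph{orbifold} is a smooth separated Deligne--Mumford stack of finite type, with trivial generic stabilizers and quasi-projective coarse space. It is \emph{Gorenstein} if the stabilizers act on the tangent spaces with determinant one. Degrees are complex degrees, shifted by the age. We fix $E=\sum n_iE_i$, with all $n_i>0$, such that $-E$ is $f$-ample and $Y$ is the blow-up of the ideal $f_*\cO(-E)$, with exceptional divisor $E$. This is possible because $X$ is $\mathbf Q$-factorial.

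\section{Crepant resolution conjecture}

We define the two families of products, and then state the facts from Gromov--Witten theory that will be used.

\subsection{Motives and quantum corrections}\label{ss:products}
The orbifold motive is $\h_{orb}(\cX)=\h(I\cX)(-\age)$, where $I\cX$ is the inertia stack. It is an object of the category $\CHM_\C$ of complex Chow motives; see \cite[\S2]{FT}. We write $\overline M_{0,k}$ for moduli of (twisted) stable maps. Evaluation maps are normalized as in \cite{AGV}, and $\check\ev$ denotes evaluation followed by the inversion of the inertia stack. Set
\begin{align*}
\star_\tau&=\sum_{f_*\beta=0}e^{\tau\cdot\beta}\,(\ev_1,\ev_2,\ev_3)_*[\overline M_{0,3}(Y,\beta)]^{vir},\\
\circ_t&=\sum_{k\ge0}\frac1{k!}\,(\ev_1,\ev_2,\check\ev_3)_*\Bigl(\prod_{j=4}^{k+3}\ev_j^*t\cap[\overline M_{0,k+3}(\cX,0)]^{vir}\Bigr).
\end{align*}
A contracted class $\beta$ is recorded by the numbers $E_i\cdot\beta$. Since $f$ is crepant and $t$ has age one, each coefficient is a morphism $\h\otimes\h\to\h$. Let $O_\sY$ be the ring of formal series $\sum c_\beta e^{\tau\cdot\beta}$ over effective contracted classes, and let $O_\sX=\C[[t]]$.

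\subsection{Givental's cone}\label{ss:cone}
Let $P$ be an orbifold with a torus action, projective over an affine cone that the torus contracts. Let $H$ be the even equivariant cohomology of $IP$, completed with respect to the degree. Evaluation maps are proper. The \emph{cone} of $P$ consists of the series
\begin{equation}\label{eq:cone}
z+\mathbf t(-z)+\sum_{\beta,k}\frac{Q^\beta}{k!}\,\check\ev_{1*}\Bigl(\frac{\prod_{j=2}^{k+1}\ev_j^*\mathbf t(\psi_j)}{z-\psi_1}\cap[\overline M_{0,k+1}(P,\beta)]^{vir}\Bigr),
\end{equation}
where $\mathbf t(z)\in H[[z]]$ depends on formal parameters and is topologically nilpotent. For constant $\mathbf t=\tau$ this is the $J$-function. Its differential $L_P(\tau)$ satisfies $J=zL_P(\tau)1$. Write $*$ for the big quantum product, and $\delta_DQ^\beta=(D\cdot\beta)Q^\beta$ for a divisor $D$.

\begin{enumerate}[(G1)]
\item One has $z\partial_\alpha L_P=L_P\circ(\alpha*)$ and $(z\delta_D+D\cup)L_P=L_P\circ(D*)$.
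\item A family of points of the cone lies in $zL_P(\tau)H[[z]]$ for a unique $\tau$. Its derivatives with respect to the parameters lie in $L_P(\tau)H[[z]]$. See \cite{Giv} and \cite[Appendix B]{CCIT1}.
\item Let $P$ be a manifold and $N$ a line bundle with first Chern class $\rho$. Let an extra $\Gm$, with parameter $\lambda$, scale $N$. The cone twisted by the inverse Euler class of $N$ is $\Delta$ times the untwisted cone with Novikov variables $Q^\beta\lambda^{-\rho\cdot\beta}$. Here
\[
\Delta=\exp\Bigl(\sum_{k\ge1}\sum_{j=0}^{k+1}c_{kj}\,\lambda^{-k}\rho^{k+1-j}z^{j-1}\Bigr)
\]
for universal rational numbers $c_{kj}$. This is quantum Riemann--Roch \cite{CG}.
\end{enumerate}
These facts come from identities between classes on the moduli spaces, so they apply equivariantly whenever the evaluation maps are proper.

\section{Proof of Theorem \ref{thm:main}: reduction to linear models}\label{s:models}

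\subsection{Natural correspondences}
Let $x\in\cX$ have stabilizer $G$, and put $V=T_x\cX/(T_x\cX)^G$. Label each element of $G$ of age one by the index of its junior sector. We call $(V,G)$, with these labels, the \emph{model} at $x$. There are finitely many models up to isomorphism, including the trivial model $(0,1)$.

\begin{defi}
An \emph{admissible orbifold} is a Gorenstein orbifold $\cU$, with junior sectors labelled in $\{1,\dots,r\}$, all of whose models are models of $\cX$. Its coarse space is denoted by $U$. A morphism $\cU'\to\cU$ is \emph{transverse} if it induces an isomorphism of labelled models at every point.
\end{defi}

\'Etale locally on $U$, an admissible orbifold is the product of $[V/G]$ and a smooth variety. For a transverse morphism, $U'$ and $U$ are locally smooth over the same $V/G$, compatibly with $U'\to U$. In particular $U'\to U$ is a local complete intersection morphism.

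Every admissible orbifold has a preferred crepant resolution. Suppose $g$ has age one and eigenvalues $e^{2\pi ia_j}$, with $0\le a_j<1$. Let $v_g$ be the monomial valuation giving weight $a_j$ to the $j$-th eigen-coordinate. Any function with the same eigenvalue as this coordinate has valuation at least $a_j$, so $v_g$ does not depend on the coordinates. The $v_g$ are the valuations of the exceptional divisors \cite{IR}. The conditions $v_g\ge n_i$, for $g$ of label $i$, therefore define an ideal $\mathcal I\subset\cO_U$, which for $\cU=\cX$ is $f_*\cO(-E)$. Its blow-up $Y_\cU$ is locally modelled on $Y$. It carries divisors $E_i$ and $E$.

\begin{defi}
A \emph{natural space} $\sP$ assigns to each admissible $\cU$ an orbifold $P_\cU$, projective over $U$, compatibly with base change along transverse morphisms. A \emph{natural correspondence} from $\sP_1,\dots,\sP_k$ to $\sP$ is a family of classes in
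\[
\CH_*\bigl(IP_{1,\cU}\times_U\dots\times_UIP_{k,\cU}\times_UIP_\cU\bigr)
\]
compatible with Gysin pull-back along transverse morphisms. For $k=0$ we call it a natural class.
\end{defi}

We write $\sX$ and $\sY$ for the natural spaces $\cU\mapsto\cU$ and $\cU\mapsto Y_\cU$. Natural correspondences can be composed, and they act multilinearly on Chow groups and on cohomology.

Genus zero Gromov--Witten correspondences for curves contracted in $U$ are natural, with or without $\psi$-classes. Indeed, the moduli spaces commute with base change. Since the curves have genus zero, the obstruction theories differ by the cotangent complex of $U'\to U$, so the virtual classes are compatible with Gysin pull-back \cite{KKP}.

Equivariant groups will be computed on finite-dimensional approximations of the Borel construction. These are again admissible, so natural correspondences act on equivariant groups.

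For each model choose a maximal torus $T_V$ in the centralizer of $G$ in $\mathrm{GL}(V)$. It contains the scalars. Let $S_V=H^*(BT_V)$, with augmentation ideal $\fm$, and set
\[
H_V(\sP)=H^{ev}_{T_V}(IP_{[V/G]}).
\]
The scalars contract $IP_{[V/G]}$ onto a compact subset, so its cohomology is pure and $H_V(\sP)$ is a finite free $S_V$-module. The \emph{realization} of a natural correspondence is the collection of its actions on these modules, for all models. Let $\Nat^d(\sP_1,\dots,\sP_k;\sP)$ be the space of realizations of degree $d$. \emph{It is finite-dimensional, and zero for $d\ll0$.} Restriction to the fibre over a smooth point of $V/G$ gives a map $\varepsilon\colon H_V(\sP)\to H_0(\sP)$ to the trivial model, which commutes with all realizations.

\begin{lemma}\label{lem:low}
For $\sP=\sX,\sY$ one has $\Nat^0(;\sP)=\C\cdot1$ and $\Nat^1(;\sP)=\fa_\sP$.
\end{lemma}
\begin{proof}
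The map from $U_{reg}$ to a point is transverse. Hence a natural class is constant on $U_{reg}$ in degree zero, and vanishes there in degree one. In the second case it is a combination of exceptional divisors, or of junior sectors. The coefficients are determined \'etale locally on $U$, because exceptional divisors are numerically independent over $U$. Every model occurs in $\cX$, where each label belongs to a single component. So the coefficients depend only on the label.
\end{proof}

\subsection{Lifting to Chow motives}

\begin{prop}\label{prop:lift}
Let $\sP_1,\dots,\sP_k,\sP\in\{\sX,\sY\}$. A natural correspondence $\gamma$ with zero realization acts as zero on the Chow groups attached to every admissible $\cU$.
\end{prop}

Take $\cU=\cX\times M$, for all smooth projective $M$, and apply Manin's identity principle. We conclude that \emph{elements of $\Nat$ involving only $\sX$ and $\sY$ define morphisms of Chow motives, compatibly with composition.}

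\begin{proof}
We use induction on the largest order of a stabilizer. Let $\mathcal S\subset\cU$ be the smooth closed substack where this order is attained, and let $N$ be its normal bundle.

\emph{Step 1: $\gamma$ acts as zero for $N$.} We may assume that $\mathcal S$ is connected, with model $(V,G)$. The structure group of $N$ is the group of label-preserving elements of the normalizer of $G$, which is reductive. By the splitting principle, a transverse base change that is injective on Chow groups reduces it to $G\cdot T_V$. Then $IP_N$ is a bundle over a smooth variety $S'$, associated with a torsor under a torus isogenous to $T_V$.

We claim that the equivariant Chow group of $IP_{[V/G]}$ equals $H_V(\sP)$, and that it generates $\CH^*(IP_N)$ over $\CH^*(S')$. For $\sX$ this is clear. For $\sY$ it follows from the Bia\l ynicki-Birula decomposition, because the fixed components of $T_V$ have Tate motives (Lemma \ref{lem:tate} below). As $\gamma$ is $\CH^*(S')$-multilinear and vanishes on these generators, it acts as zero. The same argument works equivariantly for the scaling action on $N$. If the stabilizers are trivial, then $N=\cU$ and we are done.

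\emph{Step 2.} Let $\mathcal D\to\mathbf A^1$ be the deformation of $\cU$ to the normal bundle $N$, with its $\Gm$-action. It is admissible. Given inputs $\alpha_j$ over $\cU$, extend them to equivariant classes $\tilde\alpha_j$ over $\mathcal D$, and put $c=\gamma(\tilde\alpha_1,\dots,\tilde\alpha_k)$. By induction, $c$ vanishes over the complement of $\mathcal S\times\mathbf A^1$. By Step 1 it vanishes over $N$, and hence on every fixed component.

The part of $IP_{\mathcal D}$ lying over $\mathcal S\times\mathbf A^1$ is the union of the attracting cells. Order these cells so that their successive unions are closed. Suppose $c$ is supported on the first $j$ cells, with component $c_j$ on the $j$-th. Restricting to the fixed locus of this cell shows that $c_j$ is killed by the Euler class of the normal bundle of the cell. All weights of that bundle are non-zero, so $c_j=0$. Descending induction on $j$ gives $c=0$, and restriction to the fibre $\cU$ finishes the proof.
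\end{proof}

The following lemma was used in Step 1.

\begin{lemma}\label{lem:tate}
For every model, the fixed components of $T_V$ on $Y_V:=Y_{[V/G]}$ have Tate motives.
\end{lemma}
\begin{proof}
Say that a quotient stack $\mathcal Z$ has property (K) if
\[
G_0(\mathcal Z)\otimes K_0(M)\to G_0(\mathcal Z\times M)
\]
is surjective for all smooth projective $M$. This property passes to open substacks and to affine bundles, and it can be checked on the strata of a stratification.

Let $\Gamma$ be a linear algebraic group acting linearly on $V$, containing $G$ as a normal subgroup and preserving the labels. Assume that its identity component is a central $\Gm$ acting by scalar multiplication. Let $C_V\subset Y_V$ be the fibre over the origin and $\bar\Gamma=\Gamma/G$. We show by induction on $|G|$ that $[Y_V^{\Gm}/\bar\Gamma]$ and $[C_V/\bar\Gamma]$ have (K). For the trivial model both stacks are $B\Gamma$, and the claim is clear.

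Stratify $(V\setminus0)/G$ by the stabilizer $G'\subsetneq G$. Let $(V',G')$ be the corresponding model and $\Gamma'=N_\Gamma(G')$. The corresponding stratum of $[(Y_V\setminus C_V)/\bar\Gamma]$ is open in
\[
[(V^{G'}\times C_{V'})/(\Gamma'/G')].
\]
So $[(Y_V\setminus C_V)/\bar\Gamma]$ has (K) by induction.

Now vary the linearization of $\Gm$ on $Y_V$. The semistable locus goes from $\emptyset$ to $Y_V\setminus C_V$, and every fixed component occurs at some wall. Since $Y_V$ is crepant, the sum of the tangent weights at every fixed point is $\dim V>0$. The wall-crossing theorem of \cite{BFK,HL} then says that the derived category after a wall has a semiorthogonal decomposition into the category before the wall and a positive number of consecutive weight subcategories of the fixed locus. The first weight can be chosen freely.

Thus every weight subcategory of the fixed locus at each wall is a semiorthogonal component of $D^b([(Y_V\setminus C_V)/\bar\Gamma])$. These decompositions are compatible with taking the product with $M$. Hence $[Y_V^{\Gm}/\bar\Gamma]$ has (K). So does $[C_V/\bar\Gamma]$, which is stratified by affine bundles over the fixed locus.

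Finally take $\Gamma=G\times\Gm$. Property (K) decomposes the diagonal of each component of $Y_V^{\Gm}$ into exterior products, so these components have Tate motives. The motives of the $T_V$-fixed components are, up to twist, direct summands of them.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: the formal correspondence}\label{s:formal}

\subsection{A natural cobordism}

\begin{prop}\label{prop:W}
There is a natural space $\sW$ with a natural $\Gm$-action and an equivariant morphism $W_\cU\to U\times\PP^1$ such that:
\begin{enumerate}[(a)]
\item the morphism is an isomorphism over $U_{reg}$, and $W_\cU$ has a natural divisor that is ample over $U$;
\item the part of $W_\cU$ over $\PP^1\setminus0$ is $\cU\times(\PP^1\setminus0)$;
\item $W_\cU$ contains the total space of $\cO(-E)$ on $Y_\cU$, with its scaling action, as an invariant open subset.
\end{enumerate}
\end{prop}
\begin{proof}
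We first construct natural ideals $\cJ_1,\dots,\cJ_k$ on $\cU$, trivial over $U_{reg}$, with the following property. If a representable morphism $\mathcal Z\to\cU$ makes them invertible, then the stabilizers of $\mathcal Z$ act faithfully on $\bigoplus\cJ_j\cO_{\mathcal Z}$.

Starting from $\cU$, perform a sequence of blow-ups. At each stage let $K_x$ be the kernel of the action of the stabilizer of $x$ on the exceptional line bundles created so far. Suppose that all $|K_x|\le m$, where $m>1$ and the initial value of $m$ is the largest order of a stabilizer of $\cX$. The locus $|K_x|=m$ is locally the fixed locus of $K_x$, so it is smooth and closed. Blow it up. As $K_x$ fixes no non-zero normal vector, all kernels now have order at most $m-1$. Continue until they are trivial. The $j$-th stage is the blow-up of a natural ideal $\cJ_j$ on $\cU$, whose pull-back is the $j$-th exceptional ideal times a power of $\cJ_{j-1}$. These ideals have the required property.

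Let $s$ be the coordinate of $\PP^1$ and let $W_0$ be the blow-up of $U\times\PP^1$ along $(\mathcal I,s)$. Let $Z_1$ be the strict transform of $U_{sing}\times\PP^1$ and $Z_2$ the exceptional divisor. The charts $\cO_U[\mathcal I/h][s/h]$, for $h\in\mathcal I$, show that $W_0\setminus Z_1$ is the union of $U_{reg}\times\PP^1$ and the total space of $\cO(-E)$. We want the stack structure of $\cU\times\PP^1$ away from $Z_2$, and none away from $Z_1$.

Take the blow-up of $\cU\times\PP^1$ along $(\mathcal I,s)$, whose coarse space is $W_0$. Blow up the sum of the ideals of $Z_1$ and $Z_2$. This produces a Cartier divisor $\Xi$ and disjoint residual loci $Z_1'$, $Z_2'$. Next blow up the ideals $\cJ_j+\cO(-n\Xi)$, with $n$ so large that in all models they agree with $\cJ_j$ outside $Z_1'\cup Z_2'$. We obtain $k$ line bundles, trivial outside $\Xi$.

On the complement of $Z_1'$, replace the stack by its relative coarse space over $B\Gm^k$ \cite{AOV}. Locally, this divides by the kernel of the action on the line bundles. Outside $Z_2'$ that kernel is trivial, so the result glues to the unmodified complement of $Z_2'$. The stack so obtained equals $W_0$ away from $Z_1$, and equals $\cU\times\PP^1$ away from $Z_2$. Its singularities lie over $Z_1\cap Z_2$. Let $W_\cU$ be its functorial resolution \cite{Kol}.

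Properties (a)--(c) hold by construction. All steps are equivariant and commute with smooth transverse morphisms. So $W_\cU$ is locally pulled back from the models, which gives compatibility with all transverse morphisms.
\end{proof}

Thus $\sX$ and $\sY$ are fixed divisors of $\sW$, over $\infty$ and $0$. Let $i_\sP$ be their inclusions and $p_\sP$ their equivariant classes. We choose the parameter $\lambda$ of $\Gm$ so that the normal bundles have classes $-\lambda$ and $\lambda-E$ respectively. From now on, $H_V(\sW)$ and all correspondences involving $\sW$ are also $\Gm$-equivariant.

\subsection{Resolution side and orbifold side}
Let $D_i\subset\sW$ be the closure of the preimage of $E_i$ in the total space of $\cO(-E)$. It restricts to $E_i$ on $\sY$ and to zero on $\sX$. Choose natural relatively ample Cartier divisors $H_j$ on the coarse space whose span contains the $D_i$, the $p_\sP$ and $K_{W/U}$. Put $Q^\beta=\prod_jQ_j^{H_j\cdot\beta}$, and let $\ell$ be the class of the general fibre $\PP^1$.

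The class $e_i$ extends to the fundamental class of the sectors of $\sW$ that meet the junior sectors of $\sX$ with label $i$. Write $\theta=\sum\theta_ie_i$, and set
\[
R=\C[\lambda][[Q,\theta]],\qquad\Lambda=\C[\lambda^{\pm1}][[Q,\theta]].
\]
We grade by $\deg\lambda=\deg z=1$, $\deg\theta_i=0$ and $\deg Q^\beta=c_1(\sW)\cdot\beta$.

For a coefficient ring $k$, we write $H(\sP)_k$ for the $\fm$-adically completed scalar extension of $H_V(\sP)$, with $V$ left implicit. If $k$ is a field containing $\C(\lambda)$, a collection of operators, one for each model, is called \emph{natural} if modulo each power of $\fm$ it is a $k$-linear combination of realizations. A series is natural if its coefficients are. Compositions and inverses of natural operators are natural; for inverses of endomorphisms, apply Cayley--Hamilton modulo each power of $\fm$.

We consider the quantum product of $\sW$ at the point $\theta+u$. Here $u$ is a formal general element of $H_V(\sW)$, introduced separately for each model.

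\begin{prop}\label{prop:ends}
For $\sP=\sX,\sY$ there are a class $\tau_\sP\in H(\sP)_\Lambda[[u]]$ of total degree one and an operator
\[
\Psi_\sP\colon H(\sW)_\Lambda[[u,z]]\to H(\sP)_\Lambda[[u,z]]
\]
with the following properties. The product on the target is taken at $\tau_\sP$, with Novikov variables $Q^\beta\lambda^{E\cdot\beta}$ when $\sP=\sY$.
\begin{enumerate}[(a)]
\item Modulo $(Q,\theta,u)$, the operator $\Psi_\sP$ is $i_\sP^*$ followed by multiplication by a unit.
\item The map $\kappa_\sP(\alpha)=\partial_\alpha\tau_\sP$ is an algebra homomorphism, and
\begin{equation}\label{eq:flat}
z\partial_\alpha\Psi_\sP+(\kappa_\sP(\alpha)*)\Psi_\sP=\Psi_\sP(\alpha*).
\end{equation}
For a divisor $D$ in the span of the $H_j$, the same equation holds with $\delta_D$ in place of $\partial_D$, and $\kappa_\sP(D)=i_\sP^*D+\delta_D\tau_\sP$.
\item At $u=0$, both $\tau_\sP$ and $\Psi_\sP$ are natural. The components $\tau_\sP^1$ of cohomological degree one satisfy $\tau^1_\sX\equiv\theta$ and $\tau^1_\sY\equiv0$ modulo $Q$.
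\end{enumerate}
\end{prop}
\begin{proof}
Apply virtual localization \cite{GP} for $\Gm$ to $i_\sP^*J_\sW$, as in \cite{Br,CCIT2,Ir1}. Modulo each power of $\fm$, its coefficients are rational functions of $z$ and $\lambda$. We expand them at $z=0$.

On a fixed stable map, the first marking lies either on a cover of an orbit leaving $\sP$, or on a maximal connected subcurve mapped into $\sP$. In the first case $\psi_1$ has non-zero weight, so the contribution is regular at $z=0$. Let $\mathbf t(-z)$ be $i_\sP^*(\theta+u)$ plus the sum of these contributions.

In the second case, the rest of the curve consists of tails of the first kind, attached at nodes. The smoothing of each such node has non-zero weight, and its inverse Euler class replaces $z$ by $-\psi$. Summing over the tails therefore inserts $\mathbf t(\psi)$ at the other special points of the subcurve. The subcurve itself contributes the virtual class of $\sP$, twisted by the inverse Euler class of the normal bundle. Thus $i_\sP^*J_\sW$ has the form \eqref{eq:cone} for this twisted theory.

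On the orbifold side the normal bundle is trivial, so the twisting has no effect; put $\Delta_\sX=1$. On the resolution side let $\Delta_\sY$ be given by (G3), with $\rho=-E$. Differentiating in $u$ and using (G2), we obtain
\begin{equation}\label{eq:birk}
\Delta_\sP^{-1}\,i_\sP^*L_\sW=L_\sP(\tau_\sP)\,\Psi_\sP
\end{equation}
with $\Psi_\sP$ regular in $z$.

At $Q=\theta=u=0$ we have $L_\sW=1$. Hence $\tau_\sP/z$ is the polar part of $-\log\Delta_\sP$, and $\tau_\sP$ has cohomological degree at least two. This gives (a). The congruences in (c) follow in the same way, since $\theta$ restricts to $\theta$ on $\sX$ and to zero on $\sY$. Differentiating \eqref{eq:birk} and using (G1) gives the equations in (b). At $z=0$ they show that $\kappa_\sP$ is multiplicative, because $\Psi_\sP$ is surjective.

It remains to prove naturality at $u=0$. The expansion of $i_\sP^*L_\sW$ at $z=\infty$ is natural. Modulo a power of $\fm$, naturality is a linear condition on a rational function with values in a finite-dimensional space. So the expansion at $z=0$ is natural too. Now apply \eqref{eq:birk} to $1$, and solve for $\tau_\sP$ and $v=\Psi_\sP1$ order by order in $(Q,\theta)$. If $\tau_0,v_0$ are the constant terms, the new terms $\tau',v'$ at each order satisfy
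\[
v'+\tau'v_0/z=e^{-\tau_0/z}\cdot(\text{a natural class already determined}).
\]
They are therefore natural. Then so is $\Psi_\sP$, by \eqref{eq:birk}.
\end{proof}

Put $u=0$, and filter $H(\sP)_\Lambda$ by cohomological degree. All contracted curves on $\sX$ and $\sY$ have $c_1=0$. Hence the product at $\tau_\sP$ respects the filtration, and the components of $\tau_\sP$ of degree at least two do not affect the associated graded product. That product is therefore the realization of $\circ_t$ or of $\star_\tau$, under the substitutions
\begin{equation}\label{eq:subst}
t\mapsto\tau^1_\sX,\qquad e^{\tau\cdot\beta}\mapsto Q^\beta\lambda^{E\cdot\beta}e^{\tau^1_\sY\cdot\beta}.
\end{equation}
Here $\tau^1_\sP\in\fa_\sP\otimes\Lambda$ by Lemma \ref{lem:low}. By (c), these substitutions embed $O_\sX$ and $O_\sY$ in the part of degree zero of $\Lambda$.

\subsection{The multiplicative correspondence}
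For the trivial model, $\sW$ is $\PP^1$. Its quantum cohomology is
\[
R'=R[\sigma_\sX,\sigma_\sY]/(\sigma_\sY-\sigma_\sX-\lambda,\ \sigma_\sX\sigma_\sY-Q^\ell),
\]
with $\sigma_\sP=p_\sP$. The discriminant $\lambda^2+4Q^\ell$ is not a square in the factorial ring $\C[[\lambda,Q,\theta]]$, by Weierstrass preparation. So $R'$ is a domain; let $K$ be its fraction field. The two maps $\kappa_\sP$ for this model are embeddings of $R$-algebras $\iota_\sP\colon R'\to\Lambda$. Modulo $Q$, the embedding $\iota_\sP$ sends $\sigma_\sP$ to $\pm\lambda$ and the other generator to zero.

Let $K_\sP$ denote $\Frac\Lambda$, regarded as an extension of $K$ through $\iota_\sP$. Let $\Omega$ be the residue field of $K_\sX\otimes_KK_\sY$ at \emph{any} minimal prime. In characteristic zero this ring is reduced and its minimal primes are stable under derivations, so the $\delta_D$ act on $\Omega$. We extend the data for $\sP$ to $\Omega$ through $K_\sP$.

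\begin{prop}\label{prop:sheets}
Over $\Omega$ there is an isomorphism
\[
\Phi\colon H(\sY)_\Omega[[u,z]]\to H(\sX)_\Omega[[u,z]]
\]
with $\Psi_\sX=\Phi\Psi_\sY$. At $u=0$, both $\Phi$ and $\Phi^{-1}$ are natural.
\end{prop}
\begin{proof}
First put $u=0$ and consider the quantum algebra $A=H(\sW)_K$. Let $A_\sP$ be the largest direct factor of $A$ on which $p_\sP-\sigma_\sP$ is topologically nilpotent. We claim that $A_\sX=A_\sY$.

Over $\Lambda$, the classical idempotent of the fixed component $\sP$ lifts to an idempotent $\pi_\sP$ for the quantum product. By Proposition \ref{prop:ends}(a) and (b), $\kappa_\sP$ kills $1-\pi_\sP$ and identifies the factor cut out by $\pi_\sP$ with $H(\sP)_\Lambda$. Over $K_\sP$ this factor is a \emph{local} ring, because its product is filtered and its part of degree zero is one-dimensional. Its residue map is $\varepsilon\kappa_\sP$. By naturality, this sends $p_{\sP'}$ to $\iota_\sP(\sigma_{\sP'})$ for both choices of $\sP'$. So the factor is contained in the extension to $K_\sP$ of both $A_\sX$ and $A_\sY$.

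On the complementary factor, $p_\sP$ vanishes modulo $(Q,\theta)$, whereas $\iota_\sP(\sigma_\sP)$ is a unit of $\Lambda$. Hence the factor cut out by $\pi_\sP$ is exactly the extension of $A_\sP$. We obtain $A_\sP\subset A_{\sP'}$ for all $\sP$ and $\sP'$, which proves the claim.

Idempotents lift uniquely in the variables $u$. So over $\Omega$ the kernels of $\Psi_\sX$ and $\Psi_\sY$ agree modulo $z$. Suppose that $\Psi_\sX$ is non-zero on $\ker\Psi_\sY$. Divide this restriction by the largest possible power of $z$, and set $z=0$. By \eqref{eq:flat}, the resulting non-zero map intertwines the actions of $p_\sY-\sigma_\sY$. But this element is invertible on the source and topologically nilpotent on the target, a contradiction.

By symmetry the two kernels are equal, so $\Phi$ exists. The formula
\[
\Phi=\Psi_\sX\,i_{\sY*}\,(\Psi_\sY\,i_{\sY*})^{-1}
\]
and its analogue for $\Phi^{-1}$ prove naturality.
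\end{proof}

It follows from \eqref{eq:flat} that
\begin{equation}\label{eq:Phi}
z\partial_\alpha\Phi+(\kappa_\sX(\alpha)*)\Phi=\Phi(\kappa_\sY(\alpha)*),
\end{equation}
and likewise for the $\delta_D$. In particular, $\Phi|_{z=0}$ is an algebra isomorphism $\phi$ followed by multiplication by a unit. To remove the higher components of $\tau_\sP$, we pass to associated graded objects.

\begin{lemma}\label{lem:filt}
At $u=0$, both $\Phi$ and $\Phi^{-1}$ preserve the filtration by total degree, where $z$ has degree one and $\Omega$ has degree zero.
\end{lemma}
\begin{proof}
We may assume $V\ne0$. We first treat $\phi$. For the scalar torus, the equivariant orbifold ring of $[V/G]$ is the Rees algebra of the centre of $\C[G]$ for the age filtration. Thus the discriminant of $\circ_t$ over $S_V$ is non-zero, and the associated graded algebra of $H(\sX)_\Omega$ is reduced.

Let $a\in H(\sY)_\Omega$ have order at least $d$. Then $a^k\in\fm^{kd-C}H(\sY)_\Omega$ for a constant $C$, so $\phi(a)^k$ has order at least $kd-C$. By reducedness $\phi(a)$ has order at least $d$. The filtration steps have the same finite codimensions on both sides, by the McKay correspondence \cite{Bat,DL}. So $\phi$ is a filtered isomorphism. In particular, the graded algebra on the resolution side also has non-zero discriminant.

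Complete $\Frac(S_V\otimes\Omega)$ for the $\fm$-adic valuation. Let $\mathbb O$ be its valuation ring and $\varpi\in S_V$ a non-zero linear form. For each $\sP$, the elements $\varpi^{-\deg\gamma}\gamma$, with $\gamma$ homogeneous, span an \'etale $\mathbb O$-algebra. After a finite unramified extension of $\mathbb O$, it has a basis of idempotents $\epsilon_j$, and $\phi$ matches the two bases.

Consider the big quantum product at $\tau_\sP|_{u=0}+\sum y_j\varpi\epsilon_j$. By the dimension formula, its structure constants in this basis lie in $\mathbb O[[y]]$. With $w=z/\varpi$, the quantum connection takes the form $d+w^{-1}\omega$. The matrix $\omega$ has entries over $\mathbb O[[y]]$, and its eigenvalues at $y=0$ are the $dy_j$. These are distinct modulo $\varpi$. So the usual recursion in powers of $w$ diagonalizes the connection by a frame over $\mathbb O[[y,w]]$ that lifts the idempotents.

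Pull these frames back to the variables $u$. The eigenvalues remain distinct, because $\kappa_\sP$ is surjective. The lowest power of $z$ in \eqref{eq:Phi} then shows that $\Phi$ is diagonal in these frames.

At $u=0$, the matrices of $\Phi^{\pm1}$ in homogeneous bases have entries in $\mathbb O[[w]]$. Hence each diagonal entry is a unit of $\mathbb O[[w]][\varpi^{-1}]$. Since $\varpi$ is prime in $\mathbb O[[w]]$, this entry is $\varpi^k$ times a unit of $\mathbb O[[w]]$. Its value at $w=0$ is a unit of $\mathbb O$, so $k=0$. Thus $\Phi$ identifies the two $\mathbb O[[w]]$-lattices, which is the assertion.
\end{proof}

Write $\delta_i=\delta_{D_i}$. In view of \eqref{eq:subst}, put $\delta_it=\delta_i\tau_\sX^1$ and $\delta_i\tau=E_i+\delta_i\tau^1_\sY$.

\begin{prop}[Formal correspondence]\label{prop:formal}
There is a finite sum
\[
g=\sum_{j\ge0}z^jg_{-j},\qquad g_{-j}\in\Nat^{-j}(\sY;\sX)\otimes\Omega,
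\]
with an inverse of the same form, such that $g(1)=1$, the map $g_0$ carries $\star_\tau$ to $\circ_t$, and
\begin{equation}\label{eq:gauge}
z\delta_ig+(\delta_it\,\circ_t)\,g=g\,(\delta_i\tau\,\star_\tau)\qquad(1\le i\le r).
\end{equation}
The $\delta_i\tau$ and the $\delta_it$ are bases of $\fa_\sY\otimes\Omega$ and $\fa_\sX\otimes\Omega$ respectively.
\end{prop}
\begin{proof}
Take the associated graded map of $\Phi|_{u=0}$. It sends $1$ to a scalar, which can be computed in the trivial model. This scalar is killed by the $\delta_i$, since $D_i\cdot\ell=0$. Dividing by it gives $g$, and \eqref{eq:gauge} is the associated graded equation of \eqref{eq:Phi}. Finally $\delta_i\tau\equiv E_i$ modulo $Q$, and applying \eqref{eq:gauge} to $1$ gives $\delta_it=g_0(\delta_i\tau)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: algebraicity and continuation}\label{s:analytic}

By Proposition \ref{prop:formal} and the Nullstellensatz, there are mutually inverse, unit-preserving elements of $\Nat^0(\sY;\sX)$ and $\Nat^0(\sX;\sY)$ over $\C$. We use them to transport $\circ_t$ to $\sY$ and to identify $\fa_\sX$ with $\fa:=\fa_\sY$. From now on $z=1$.

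\subsection{Flat families}
Put $\cE^d=\Nat^d(\sY;\sY)$ and $\cV=\Nat^0(\sY,\sY;\sY)$. Let $\cG$ be the group of units $g$ of the finite-dimensional algebra $\cE^{\le0}$ such that $g(1)=1$. It is open in an affine space, hence connected. Let $\mathfrak g$ be its Lie algebra. Elements of $\cE^{<0}$ kill $\fa$, by Lemma \ref{lem:low} and restriction to the trivial model.

A \emph{flat family} is a family of commutative associative products $m(y)\in\cV$ with unit $1$, depending on $y\in\fa$, such that $\partial_am(b,\cdot)=\partial_bm(a,\cdot)$ for $a,b\in\fa$. Its coefficients may be holomorphic functions, or elements of $O_\sX$ or $O_\sY$. Both $\circ_t$ and $\star_\tau$ are flat families.

Following Cartan's method of moving frames, consider on the product of the parameter space with $\cG$
\[
\tilde m=g_0^{-1}m(g_0\cdot,g_0\cdot),\qquad\vartheta=g^{-1}dg+g^{-1}m(dy,g\,\cdot).
\]
The part of $\vartheta$ of degree one is $\tilde m(g_0^{-1}dy,\cdot)$, and the remainder takes values in $\mathfrak g$. So there are unique vector fields $\xi_a$ for $a\in\fa$, and $\eta_b$ for $b\in\mathfrak g$, with
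\[
\vartheta(\xi_a)=\tilde m(a,\cdot),\qquad\vartheta(\eta_b)=b.
\]
They span the tangent space. The $\eta_b$ generate right translations, and $\xi_a=\partial_a$ along $g=1$.

The equation $d\vartheta+\vartheta\wedge\vartheta=0$ shows that $\vartheta([\xi_a,\xi_{a'}])$ has degree one and kills $1$. Hence the $\xi_a$ commute. Right translation by $h\in\cG$ conjugates $\vartheta$ by $h$. Hence the translates of $\xi_a$, and the brackets $[\xi_a,\eta_b]$, are combinations of the $\xi$'s and $\eta$'s whose coefficients are universal linear functions of $\tilde m$.

For $\sP=\sX,\sY$, let $B_\sP\subset O_\sP\otimes\C[\cG]$ be the $\C$-algebra generated by the coordinates of $\tilde m$ and their iterated derivatives along the $\xi$'s and $\eta$'s. It is stable under $\cG$.

\begin{lemma}\label{lem:F}
Matching the generators defines an isomorphism $B_\sX\simeq B_\sY=:B$. The field $F=(\Frac B)^{\cG}$ embeds in $K$, in such a way that $\iota_\sP$ restricts to the inclusion $F\subset\Frac O_\sP\subset\Frac\Lambda$ for both $\sP$.
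\end{lemma}
\begin{proof}
Extend scalars to $\Omega$, and use the $\delta_i$ as derivations along the parameter space. By Proposition \ref{prop:formal}, left translation by $g$ identifies the two pairs $(\tilde m,\vartheta)$. It therefore identifies the vector fields and the generators.

The resulting isomorphism matches generators, so it does not depend on the minimal prime defining $\Omega$. An element of $F$ is independent of the point of $\cG$, so it gives elements $\varphi_\sP\in K_\sP$. They agree in every $\Omega$. Hence $\varphi_\sX\otimes1=1\otimes\varphi_\sY$ in the reduced ring $K_\sX\otimes_KK_\sY$. This forces both to be the same element of $K$.
\end{proof}

\subsection{Algebraicity}\label{ss:alg}
Let $v$ be the $Q$-adic order on $\Frac\Lambda$, and let $v_\sP=v\circ\iota_\sP$. These two valuations behave very differently on $F$. Since $\tau^1_\sX\equiv\theta$ modulo $Q$, \emph{the valuation $v_\sX$ is trivial on $F$}. On $O_\sY$, the valuation $v$ gives $e^{\tau\cdot\beta}$ the weight $|\beta|=\sum_jH_j\cdot\beta$.

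\begin{lemma}\label{lem:izumi}
There is a constant $C$ such that $v_\sY(a)\le C\,(v_\sX(a)+|d|)$ for every non-zero homogeneous $a\in R'$ of degree $d$.
\end{lemma}
\begin{proof}
Expand $a$ in the monomials $\sigma_\sX^jQ^\beta\theta^k$ with $j\ge0$ and $\sigma_\sY^jQ^\beta\theta^k$ with $j>0$. Under either embedding, these have distinct leading monomials. So $v_\sP(a)$ is the minimum of $v_\sP$ over the monomials that occur. Choose one that computes $v_\sX(a)$. Then $|\beta|\le v_\sX(a)$ and $j=d-\deg Q^\beta$. The value of $v_\sY$ on this monomial is at most $|\beta|+j|\ell|$, which gives the bound.
\end{proof}

\begin{prop}\label{prop:rank}
If $\varphi_1,\dots,\varphi_k\in F$ are algebraically independent over $\C$, then their differentials with respect to $\tau$ are linearly independent.
\end{prop}
\begin{proof}
Write $\varphi_j=b_j/b_0$ with $b_j\in O_\sY$, and $\varphi_j=a_j/a_0$ with $a_j\in R'$. The $b_j$ have degree zero in $\Lambda$. Taking homogeneous components, we may therefore assume that the $a_j$ are homogeneous of a common degree.

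Let $\Pi$ be a non-zero homogeneous polynomial of degree $n$ in $k+1$ variables. Since $v_\sX$ is trivial on $F$, we have $v_\sX(\Pi(a))=n\,v_\sX(a_0)$. Lemma \ref{lem:izumi} gives
\[
v(\Pi(b))=v_\sY(\Pi(a))+n\bigl(v(b_0)-v_\sY(a_0)\bigr)\le C'n,
\]
with $C'$ independent of $\Pi$ and $n$. Thus the initial forms of the series $\Pi(b)$ are Laurent polynomials of degree $O(n)$ on the torus with characters $e^{\tau\cdot\beta}$. They span a space of dimension $\binom{n+k}{k}$.

Let $F_1$ be the field generated by the initial forms of elements of $\C(\varphi_1,\dots,\varphi_k)$, and let $k_1$ be its transcendence degree. The space above lies in $\mathrm{in}(b_0)^nF_1$. A general translate of a suitable coordinate subtorus of dimension $k_1$ dominates a variety with function field $F_1$. Restriction to this translate is injective on our space, which therefore has dimension $O(n^{k_1})$. Hence $k_1\ge k$.

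So $\C(\varphi_1,\dots,\varphi_k)$ contains $k$ elements with algebraically independent initial forms. Some $k\times k$ Jacobian minor of these forms is non-zero, and it is the initial form of the corresponding minor of the elements themselves. The proposition follows.
\end{proof}

\begin{prop}\label{prop:N}
There is a finitely generated $\cG$-stable subalgebra $B'\subset B$ that contains the coordinates of $\tilde m$ and has the same fraction field as $B$. The variety $\cN=\mathrm{Spec}\,B'$ has a smooth dense $\cG$-stable open subset $\cN^\circ$ on which the $\xi$'s and $\eta$'s are regular and span the tangent bundle.
\end{prop}
\begin{proof}
The algebra $B$ is a union of finitely generated $\cG$-stable subalgebras $B'$. For each of them, Rosenlicht's theorem says that the transcendence degree is the dimension of a general orbit plus the transcendence degree of the field of invariants. The $\eta$'s span the directions along the orbits. The $\xi$'s have full rank on the invariants, by Proposition \ref{prop:rank}. So together they span all derivations from $B'$ to $\Frac B$.

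In particular, $B$ has transcendence degree at most $r+\dim\cG$. Let $F_n$ be the field generated by the derivatives of $\tilde m$ of order at most $n$. For some $n$ the extension $F_{n+1}/F_n$ is algebraic. Then $F_{n+1}$ is stable under our vector fields, so it equals $\Frac B$. This gives $B'$.

Let $\cN^\circ$ be the largest smooth open subset on which the vector fields are regular and span. It is $\cG$-stable by the transformation rule for the $\xi_a$.
\end{proof}

\subsection{Convergence}
We use the following theorem of Malgrange \cite{Mal}; see also \cite{GG}. Put $\delta=s\,d/ds$. Suppose that $y\in\C[[s]]$ satisfies a polynomial equation $\Pi(s,y,\delta y,\dots,\delta^ny)=0$. Let $\Pi_j\in\C[[s]]$ be the derivative of $\Pi$ with respect to the variable $\delta^jy$, evaluated along $y$. \emph{If $\Pi_n\neq0$ and $\ord\Pi_j\ge\ord\Pi_n$ for all $j$, then $y$ converges.} By Fuchs' criterion, the inequalities say that the linearized equation $\sum\Pi_j\delta^j$ is regular singular.

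\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
The coefficients of both products are natural of degree zero. By Proposition \ref{prop:lift} they lie in the images of finite-dimensional spaces of realizations, and it suffices to prove convergence in $\cV$.

Evaluation at $g=1$ gives a homomorphism $B\to O_\sP$ that carries $\xi_a$ to $\partial_a$. The ideal of $\cN\setminus\cN^\circ$ is non-zero and $\cG$-stable, so its image is non-zero. Restrict to the formal curve
\[
e^{\tau\cdot\beta}=c^\beta s^{-E\cdot\beta}\quad(c\in(\C^*)^r),\qquad\text{respectively}\qquad t=sc\quad(c\in\fa).
\]
For $c$ outside a hypersurface we get a point $x\in\cN^\circ(\C((s)))$. It is an integral curve of $\xi_{-E}$ for the derivation $\delta$, respectively of $\xi_c$ for $d/ds$.

The Lie derivative makes $x^*T\cN$ a differential module over $\C((s))$. The $\xi$'s and $\eta$'s generate a $\C[[s]]$-lattice in it. This lattice is $\delta$-stable, because the coefficients of the brackets are linear in $m(s)\in\cV[[s]]$. So $x^*T\cN$ and its dual are regular singular.

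Let $y(s)$ be a coordinate of $m(s)$, and let $k=\C(s)(y,\delta y,\dots)$. This field is contained in the finitely generated field obtained by adjoining $s$ to the residue field of $x$. So $y$ satisfies an irreducible equation $\Pi=0$ of minimal order $n$, and $\Pi_n\neq0$. The differential module of its linearization is $\Omega^1_{k/\C(s)}\otimes_k\C((s))$. This is a subquotient of $x^*\Omega^1_\cN$, hence regular singular. By Malgrange's theorem, $y(s)$ converges.

Finally write $y=\sum_dy_d(c)s^d$, where $y_d$ is a Laurent polynomial of degree $O(d)$. By Baire's theorem there is a bound $|y_d(c)|\le C^{d+1}$, for all $d$, on some polydisc of values of $c$. Cauchy's estimates then bound all coefficients of $y_d$ exponentially in $d$. This is the asserted convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
All elements of $B$ now converge. So each of the two families defines a holomorphic map from the product of its domain with $\cG$ to $\cN$. This map respects $\tilde m$ and the vector fields. Its image meets $\cN^\circ$, and over $\cN^\circ$ it is a submersion.

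Let $\mathcal M$ be the Zariski closure of the image of $\cN$ in the space of products on $\h(Y)$, under $\tilde m$ and Proposition \ref{prop:lift}. Let $\cG_0$ be the group of automorphisms of $\h(Y)$ induced by the $g_0$, for $g\in\cG$. The submersion for $\sY$ gives the open subset of $\mathcal M$. The map for $\sX$, evaluated at $t=0$, gives the orbifold product.
\end{proof}

\subsection{The multiplicative isomorphism}
Call two holomorphic flat families $m(y)$ and $m'(y')$ \emph{equivalent} if there are a biholomorphism $y=y(y')$ and a holomorphic map $g(y')\in\cG$ such that
\begin{equation}\label{eq:equiv}
m=g_0^{-1}m'(g_0\cdot,g_0\cdot),\qquad m(dy,\cdot)=g^{-1}dg+g^{-1}m'(dy',g\,\cdot).
\end{equation}
This says that the graph of $g$ is a leaf of the commuting fields $\xi_a$ of $m'$, that $y$ is the flow coordinate on it, and that $m$ is the restriction of $\tilde m'$.

\begin{lemma}\label{lem:extend}
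Let $m'$ be a flat family on a ball $\BB'$. Suppose that on a non-empty open subset it is equivalent to a flat family $m$. Then, after shrinking that subset, $y$ extends holomorphically and $g$ extends meromorphically to $\BB'$. Outside a proper analytic subset, $y$ is locally biholomorphic and \eqref{eq:equiv} defines an analytic continuation of $m$.
\end{lemma}
\begin{proof}
Solve $dL'=L'\,m'(dy',\cdot)$ on $\BB'$, degree by degree, with $L'\in1+\prod_{d>0}\cE^d$. Solve the same equation for $m$ on a small ball, and call the solution $L$. By \eqref{eq:equiv},
\[
L=\mathbb U\,L'g
\]
for a constant unit $\mathbb U$ of the algebra $\prod_d\cE^d$.

Let $[\ ]_{\le0}$ denote the projection to $\cE^{\le0}$. The map $h\mapsto[\mathbb UL'h]_{\le0}$ is an endomorphism of the finite-dimensional space $\cE^{\le0}$, depending holomorphically on $y'\in\BB'$. On the small ball it equals $h\mapsto[Lg^{-1}h]_{\le0}$, so it is invertible there and sends $g$ to $1$. Cramer's rule extends $g$ meromorphically.

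The component of degree one of $L(1)=\mathbb UL'(1)$ is $y$ plus a constant, so $y$ extends holomorphically. Where $g$ is regular and invertible, we have $dy=g_0^{-1}dy'$. This locus is the complement of a proper analytic subset, hence connected. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
For $x\in\cN^\circ$, the formula $m_x(y)=\tilde m(\exp(\xi_y)x)$ defines a flat family on a small ball. Consider the map
\[
(y,g)\mapsto(\exp(\xi_y)x)\cdot g\in\cN^\circ.
\]
It is equivariant and respects $\tilde m$ and the $\eta$'s. It respects the $\xi$'s along $g=1$, and hence everywhere by their transformation rule. So it is a submersion. For every $x'$ in its open image, the germ of $m_{x'}$ is equivalent to a germ of $m_x$.

Both $\star_\tau$ and $\circ_t$ have germs of the form $m_x$, and $\cN^\circ$ is connected. Hence there is a finite chain of flat families on balls, starting with a germ of $\star_\tau$ and ending with $\circ_t$ on $\BB$, in which consecutive members are equivalent on non-empty open subsets.

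Apply Lemma \ref{lem:extend} along this chain. On $\BB$ we obtain the map $\tau(t)$, the subset $Z$, and isomorphisms $\phi_t=g_0(t)$ from the continued product to $\circ_t$. These are identities between realizations. By Proposition \ref{prop:lift} they hold in $\CHM_\C$. The proof of Theorem \ref{thm:main} is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $f$ is semismall, then $\dim(Y_\cU\times_UY_\cU)\le\dim U$ for every admissible $\cU$, so $\cE^{<0}=0$. In Lemma \ref{lem:extend}, $g$ is then the inverse of the component of degree zero of $\mathbb U$. Thus $g$ is constant and $y$ is affine.

A symplectic resolution is semismall \cite{Kal}, and its Gromov--Witten classes of non-zero degree vanish in Chow groups \cite[\S2.4]{FT}. In that case $\star_\tau$ is the intersection product for every $\tau$, and $\phi_0$ is the required isomorphism.
\end{proof}

\end{document}
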